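\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,amsmath,amssymb,amsthm,algorithm,hyperref}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\wmax}{w_{\mathrm{max}}}
\newcommand{\pmax}{p_{\mathrm{max}}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{\|#1\|_{\mathbb{T}}}

\title{Quasi-Polynomial Algorithms for Knapsack on Spanning Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Knapsack is solvable in time polynomial in the number of items $n$ and the largest weight $\wmax$, however large the profits are, and symmetrically for the largest profit $\pmax$. We show that, up to a quasi-polynomial loss, this remains true when the chosen items must form a \emph{spanning tree} of a given graph. This is the classical constrained spanning tree problem. Suppressing polynomial factors in the input length, we give:
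\begin{itemize}
\item A deterministic exact algorithm with running time $2^{\polylog(n\cdot\min\{\wmax,\pmax\})}$. The known pseudo-polynomial algorithms need the weights \emph{and} the profits to be small.
\item A deterministic approximation scheme that never exceeds the budget and runs in time $2^{\polylog(n/\eps)}$. The scheme of Hassin and Levin [SICOMP'04] takes time $(1/\eps)^{O(1/\eps)}\poly(n)$.
\end{itemize}
\end{abstract}

\section{Introduction}

In the \emph{spanning tree knapsack} problem, the $n$ items are the edges of a connected multigraph. Edge $e$ has a weight $w_e\in\Z_{\ge0}$ and a profit $p_e\in\Z_{\ge0}$, and we look for a spanning tree of total weight at most $W$ and largest total profit. The minimization version is known as the \emph{constrained minimum spanning tree} problem~\cite{AAN,RG}, and our results hold for both versions. Ordinary 0-1 knapsack is the case of a path in which every item is parallel to an edge of weight and profit zero.

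For 0-1 knapsack, it is enough that one of the two sets of numbers is small. This property underlies its fully polynomial approximation scheme (FPTAS)~\cite{IK}, and much work has gone into the best running time in terms of $n$ and $\wmax$. He and Xu~\cite{HX} gave $\widetilde O(n^{3/2}\wmax)$ and $\widetilde O(n+\wmax^{5/2})$. Jin~\cite{Jin} and Bringmann~\cite{Bri} reached $\widetilde O(n+\wmax^2)$, and Zhou~\cite{Zhou} recently obtained a subquadratic bound. These algorithms combine exchange arguments with dynamic programming, and both ingredients use that items can be chosen independently of each other.

For spanning trees this independence is lost, and with it the dynamic program. Table~\ref{tab} lists what is available instead. The matrix-tree theorem solves the problem when both weights and profits are small~\cite{BP,HCP}. One must therefore round both, which violates the budget. When only the weights are small, one can guess the number of edges of each weight and use matroid intersection, at a cost exponential in $\wmax$. Likewise, the approximation schemes that respect the budget~\cite{RG,HL} are exponential in $1/\eps$, and the existence of an FPTAS is a long-standing question. To the best of our knowledge, no subexponential algorithm was known for $\wmax=\poly(n)$ or for $\eps=1/\poly(n)$.

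\begin{table}[!htbp]\centering
\begin{tabular}{|c|c|c|}
\hline
Running time & References & Guarantee\\ \hline
$\poly(n,\wmax,\pmax)$ & \cite{BP,HCP} & exact\\ \hline
$n^{O(\min\{\wmax,\pmax\})}$ & matroid intersection & exact\\ \hline
$2^{\polylog(n\cdot\min\{\wmax,\pmax\})}$ & \textbf{new} & exact\\ \hline
$\poly(n/\eps)$ & \cite{PY,HCP} & $1+\eps$, with budget $(1+\eps)W$\\ \hline
$n^{O(1/\eps)}$ & \cite{RG} & $1+\eps$\\ \hline
$(1/\eps)^{O(1/\eps)}\poly(n)$ & \cite{HL} & $1+\eps$\\ \hline
$2^{\polylog(n/\eps)}$ & \textbf{new} & $1+\eps$\\ \hline
\end{tabular}
\caption{Algorithms for the constrained minimum spanning tree problem. Here and below, running times omit a factor polynomial in the input length.}\label{tab}
\end{table}

\paragraph{Remark on related works.}
For matroids given by an independence oracle, Doron-Arad, Kulik and Shachnai~\cite{DKS} ruled out both pseudo-polynomial algorithms and an FPTAS, so the exchange axioms alone do not suffice. Eisenbrand, Rohwedder and W\k{e}grzycki~\cite{ERW} showed that finding a basis of given weight is fixed-parameter tractable in $\wmax$.

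The works closest to ours in technique are those of Jin and Mao~\cite{JM} and of Chen, Mao and Zhang~\cite{CMZa,CMZb} on subset sum and integer programming. They round a fractional solution and repair the error with a reserve of items. In~\cite{CMZb}, a failure to do so yields a thinner instance, a sublattice or a new coordinate, in the spirit of Lenstra's algorithm~\cite{Len}. Our analysis shares this outline. What is new is how to set aside a reserve inside a graph, and how to turn a failure into a decomposition of the graph. We also use Lagrangian relaxation as in~\cite{RG}, rounding on low-dimensional faces as in~\cite{GRSZ}, dissociated sets as in~\cite{Chang}, and a recursion in the style of Savitch~\cite{Sav}.

\paragraph{Overview of our results.}
\begin{itemize}
\item The first result is the exact algorithm (Theorems~\ref{thm:exact} and~\ref{thm:knapsack}). If the optimal tree nearly spans a set $X$ of edges, then after a few guesses the problem splits into one instance on $X$ and one on the other edges. The algorithm tries all sets $X$ with a short description and recurses. A structural theorem shows that polylogarithmic depth is enough.
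\item The second result is the approximation scheme (Theorem~\ref{thm:approx}), which follows by rounding only the profits.
\end{itemize}
Consequently, unless NP has quasi-polynomial algorithms, the problem is not NP-hard when the weights are unary and the profits binary, nor is it NP-hard to approximate within $1+1/\poly(n)$. We do not reach polynomial time, so the existence of an FPTAS is not settled here. The exponent of our polylogarithm is about $200$, and we have not tried to reduce it.

\section{Spanning Tree Knapsack in $2^{\polylog(n\wmax)}$ Time}

Graphs may have loops and parallel edges and need not be connected. By a \emph{tree} of a graph we mean a maximal acyclic set of edges. We solve the following problem.

\begin{problem}[\textsc{ExactTree}]
Given a graph $G=(V,E)$ with at most $n$ edges, weights $w_e\in\{0,\dots,\wmax\}$, arbitrary integer costs $c_e$ and a target $t\le n\wmax$, find a cheapest tree of weight exactly $t$, if there is one.
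\end{problem}

Replacing the cost $c$ of the $i$-th edge by $2^nc+2^{i-1}$, we assume that distinct edge sets have distinct costs. We also assume $\wmax\ge1$, and fix
\[
\lambda=C\lceil\log_2(2n\wmax)\rceil,\qquad \ell=\lambda^3,\qquad \mu=\lambda^{-80},
\]
where $C$ is a sufficiently large integer constant. We write $\|\cdot\|$ for the Euclidean norm and $\tn{x}$ for the distance from $x\in\R$ to $\Z$.

The \emph{distance} between trees $T,T'$ is $|T\setminus T'|$. A \emph{face} is a nonempty face of the convex hull of the indicator vectors of the trees. The trees in a face are the bases of a matroid (see~\cite{Sch} for background). For a scalar or vector function $h$ on $E$, put $h(T)=\sum_{e\in T}h_e$, and $h(y)=\sum_e y_eh_e$ for $y\in\R^E$. For $X\subseteq E$ and $h:E\to\R$, define the \emph{deficiency} and the \emph{gap} of a tree $T$ by
\[
\delta_T(X)=\max_{T'}|T'\cap X|-|T\cap X|,\qquad \Psi_T(h)=\max_{T'}h(T')-h(T),
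\]
where $T'$ ranges over all trees. The gap is nonnegative and convex in $h$, and adding a constant to $h$ does not change it. The next facts are standard and hold in every matroid.

\begin{lemma}\label{lem:mat}
Let $T$ be a tree.
\begin{enumerate}
\item[(a)] $\Psi_T(h)=\int_\R\delta_T(\{e:h_e>u\})\,du$. Each of $h+h'$, $\max(h,h')$ and $\min(h,h')$ has gap at most $\Psi_T(h)+\Psi_T(h')$.
\item[(b)] If $k\le\delta_T(X)$, there are $I\subseteq T\setminus X$ and $J\subseteq X\setminus T$, both of size $k$, such that $(T\setminus I)\cup J$ is a tree.
\item[(c)] For a tree $T'$ and $Z\subseteq E$, some tree within distance $|(T\triangle T')\cap Z|$ of $T$ agrees with $T'$ on $Z$.
\item[(d)] Let $y$ be a point of a face $\F$, and let $h:E\to\R^s$. Then $\F$ contains a tree $T_1$ such that $h(y)$ is a convex combination of values of $h$ at trees within distance $s$ of $T_1$.
\end{enumerate}
\end{lemma}
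\begin{proof}
The formula in (a) is the correctness of the greedy algorithm. The bound for $h+h'$ is immediate, and the other two hold because $\delta_T$ is nonnegative and submodular. For (b), repeatedly add an edge of $X$ that is not spanned by the tree's edges in $X$; its cycle has an edge outside $X$, which we remove. For (c), any disagreement with $T'$ can be removed by one exchange that creates no new disagreement. For (d), a vertex of $\{y'\in\F:h(y')=h(y)\}$ lies in a face of $\F$ of dimension at most $s$. Let $T_1,T_2$ be trees of that face. Exchanging each edge of $T_2\setminus T_1$ separately into $T_1$ gives trees of the face that, together with $T_1$, are affinely independent. So $|T_2\setminus T_1|\le s$.
\end{proof}

\paragraph{A structural result for splitting the graph.}
In the analysis, the weight of an edge is extended to a vector $a_e\in\mathbb{Q}^d$, its \emph{label}. Let $\Lambda$ be the lattice generated by the differences of labels, and let $\det\Lambda$ be its covolume within its own span, with $\det\{0\}=1$. A labelling is \emph{admissible} if $d\le\lambda$, some label is $0$, any two labels are within distance $\mu$, $\Lambda\ne\{0\}$, and $\det\Lambda\ge2^{-\lambda}$. Put
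\[
\Lambda^*=\{\theta\in\R^d:\theta\cdot x\in\Z\text{ for all }x\in\Lambda\},\qquad
|\theta|=\min_{\theta'\in\Lambda^*}\|\theta-\theta'\|.
\]
We regard $\theta\cdot a_e \bmod 1$ as the \emph{phase} of $e$, and record it by the two functions
\[
f_j(e)=\tn{\theta\cdot a_e-j/4}\qquad(j=0,1).
\]

\begin{theorem}\label{thm:structure}
Let $a$ be an admissible labelling, and let $T^*$ be the cheapest tree among those with label sum $a(T^*)$. There are $\theta\in2^{-2\lambda}\Z^d$ with $|\theta|\ge1/4$ and a function $g:E\to\R$ such that each of the four functions $h=g\pm f_j$ has the following properties.
\begin{enumerate}
\item[(i)] $\Psi_{T^*}(h)\le\lambda^{109}$.
\item[(ii)] Every set $\{e:h_e>u\}$ has the form $H_1\cup(H_2\cap H_3)$, where each $H_i$ consists of the edges on which some affine function of $(c_e,a_e,f_0(e),f_1(e))$ is positive.
\end{enumerate}
\end{theorem}

By (i), the optimal tree nearly spans most level sets of these functions, and by (ii) an algorithm can guess such sets. Splitting along them separates edges whose phases differ. The proof uses four classical results.

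\begin{lemma}\label{lem:classical}\leavevmode
\begin{enumerate}
\item[(a)] \emph{(Erd\H{o}s--P\'osa~\cite{EP})} A graph with $k\ge2$ edges outside a maximal forest has $\Omega(k/\log k)$ edge-disjoint cycles.
\item[(b)] \emph{(H\aa stad~\cite{Has})} If $L$ is a full-rank lattice in an $s$-dimensional Euclidean space and $x\notin L$, then some nonzero vector $\psi$ of the dual lattice has $\tn{\psi\cdot x}\ge\|\psi\|\operatorname{dist}(x,L)/(6s^2+1)$.
\item[(c)] \emph{(John~\cite{John})} For a convex body $K\subseteq\R^s$ there are a point $p$ and an ellipsoid $\mathcal E$ centered at $0$ with $p+\mathcal E\subseteq K\subseteq p+s\mathcal E$.
\item[(d)] \emph{(Tverberg~\cite{Tve})} Any sequence of at least $(d+1)r$ points in $\R^d$ can be partitioned into $r$ groups whose convex hulls share a point.
\end{enumerate}
\end{lemma}

The plan is to try to build a tree cheaper than $T^*$, and to read off $\theta$ from the failure. There are two difficulties. First, an exchange that is available at one tree may disappear when other edges change. We protect an exchange by fixing its whole cycle, which may be long. Second, fixing many edges may create obstacles that the original graph does not have. We therefore fix a \emph{random} set that contains each edge with small probability (Lemma~\ref{lem:reserve}). Each outcome has an obstacle (Lemma~\ref{lem:local}), and these combine into one obstacle for the whole graph (Lemma~\ref{lem:global}). We begin with three auxiliary facts.

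\begin{lemma}\label{lem:lattice}
Let $\Lambda$ be a lattice generated by vectors of length at most $1/2$.
\begin{enumerate}
\item[(a)] $\det\Lambda\le1$, and every proper sublattice, of any rank, has determinant at least $2\det\Lambda$.
\item[(b)] Every $\theta$ of length $1/2$ in the span of $\Lambda$ has $|\theta|=1/2$.
\item[(c)] Suppose $\Lambda$ has rank at most $\lambda$ and $\det\Lambda\ge2^{-\lambda}$. Then it has at most $2^\ell$ points of length at most $2^\lambda$. Moreover, a family of vectors with $|\theta-\theta'|>2^{-\lambda}$ for all pairs has at most $2^\ell$ members.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), add the generators to the sublattice one at a time. A generator in the current span that enlarges the lattice divides the determinant by an integer at least $2$. A generator outside the span multiplies it by at most $1/2$.

For the rest, work in the span of $\Lambda$. Nonzero dual vectors have length at least $2$, which gives (b). Voronoi cells of $\Lambda$ have radius at most $\lambda$, so the cells of the points in (c) fit in a cube of side $2^{\lambda+2}$. Their number is at most $2^{(\lambda+2)\lambda+\lambda}\le2^\ell$. Finally, the quotient of the span by the dual lattice has volume at most $2^\lambda$. Balls of radius $2^{-\lambda-1}$ around the members of the family embed disjointly in it, and each has volume at least $(2^{-\lambda}/\lambda)^\lambda$.
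\end{proof}

\begin{lemma}\label{lem:transfer}
Let $B\in\mathbb{Q}^{d\times s}$ and $x\in\R^d$, and let $\mathcal E\subseteq\R^s$ be an ellipsoid centered at $0$. If no $u\in\Z^s\cap\mathcal E$ has $Bu=x$, then there are $\theta\in\R^d$ and $k\in\Z^s$ such that $\tn{\theta\cdot x}\ge1/4$ and $|(B^\top\theta+k)\cdot y|\le7s^2$ for all $y\in\mathcal E$.
\end{lemma}
\begin{proof}
If $x\notin B\Z^s$, some $\theta$ has $B^\top\theta\in\Z^s$ and $\theta\cdot x\notin\Z$. Replace it by a suitable integer multiple and take $k=-B^\top\theta$.

Otherwise let $x=Bu_0$ with $u_0\in\Z^s$, and let $L=\Z^s\cap\ker B$. In the Euclidean norm with unit ball $\mathcal E$, the distance from $u_0$ to $L$ exceeds $1$. We find a functional $\psi$ of norm at most $7s^2$ that is integral on $L$ and has $\tn{\psi(u_0)}\ge1/4$. If $u_0$ is at distance at least $1/2$ from the span of $L$, a functional vanishing on $L$ will do. If not, the projection of $u_0$ to this span is at distance at least $1/2$ from $L$. Lemma~\ref{lem:classical}(b) then gives $\psi\neq0$, integral on $L$, with $\tn{\psi(u_0)}\ge\|\psi\|/(14s^2)$. Multiply it by an integer $j$ with $j\tn{\psi(u_0)}\in[1/4,1/2]$.

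Since $L$ is a direct summand of $\Z^s$, some $k\in\Z^s$ agrees with $\psi$ on $L$. Then $\psi-k$ vanishes on $\ker B$, so it equals $B^\top\theta$ for some $\theta$, and $\theta\cdot x\equiv\psi(u_0)\pmod1$.
\end{proof}

\begin{lemma}[cf.\ Linial--Saks~\cite{LS}]\label{lem:cells}
Every graph on at most $2^\lambda$ vertices has a random vertex set $Y$ that contains each vertex with probability at most $\lambda^{-5}/4$, and whose removal always leaves components of diameter at most $\lambda^7$.
\end{lemma}
\begin{proof}
By the minimax theorem it suffices, given a probability measure on the vertices, to find one such set of mass at most $\lambda^{-5}/4$. Add the uniform probability measure to the given one. Grow a ball in the remaining graph until its next layer has at most $\lambda^{-5}/8$ times its mass. Put that layer into $Y$, remove the ball and the layer, and repeat. The mass of a ball stays between $2^{-\lambda}$ and $2$, so its radius is $O(\lambda^6)$.
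\end{proof}

\paragraph{Setting aside a reserve.}
The next lemma gives a face on which the label sum is governed by a few small coordinates, and on which small errors in these coordinates can be repaired.

\begin{lemma}\label{lem:reserve}
Let $a$ be an admissible labelling and $z$ a tree. There is a random set $Z\subseteq E$, containing each edge with probability at most $\lambda^{-5}$, such that for every outcome there exist
\begin{itemize}
\item a matrix $B$ with $s\le\ell$ columns, each a point of $\Lambda$ of length at most $\ell\mu$,
\item vectors $\xi_e\in\Z^s$ with $\|\xi_e\|_\infty\le\lambda^7$, and a partition of $E$ into \emph{cells}, on each of which $a_e-B\xi_e$ is constant,
\end{itemize}
and a face $\F$ with the following properties.
\begin{enumerate}
\item[(i)] The number of edges in any given cell is the same for all trees of $\F$.
\item[(ii)] Every tree that agrees with $z$ on $Z$ is within distance $\lambda^{64}$ of a tree of $\F$.
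\item[(iii)] For every tree $T$ of $\F$ and every $u\in\Z^s$ with $\|u\|_\infty\le\lambda^{11}$, some tree within distance $\lambda^{64}$ of $T$ has label sum $a(T)+Bu$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a list of vectors \emph{dissociated} if its subset sums are distinct, and let $\langle Q\rangle$ be the set of combinations of a list $Q$ with coefficients in $\{0,\pm1\}$. Appending a vector outside $\langle Q\rangle$ keeps $Q$ dissociated. By Lemma~\ref{lem:lattice}(c), a dissociated list of points of $\Lambda$ of length at most $1$ has at most $\ell$ members.

\emph{Collecting cycles.} We keep $2\lambda^{14}$ dissociated lists $Q_j$ of label differences and an edge set $\mathcal C$, all initially empty. Put $\kappa=\lambda^{46}$. A round proceeds as follows. Let $\D=\bigcap_j\langle Q_j\rangle$, and let $z'\subseteq z$ be a tree of the contraction $G/\mathcal C$. Form an auxiliary graph on $E\setminus\mathcal C$ by joining $e$ and $f$ whenever $a_e-a_f\in\D$, and take $Y$ from Lemma~\ref{lem:cells}. The components that remain are the cells of $Y$. Let $G_Y$ be obtained from $G/\mathcal C$ by contracting $Y\cap z'$ and deleting $Y\setminus z'$. Call $Y$ \emph{good} if, in $G_Y$, the tree $z'\setminus Y$ has deficiency less than $\kappa$ on every union of cells.

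If $Y$ is good with probability at least $1/2$, we sample it conditioned on being good, set $Z=\mathcal C\cup Y$, and stop.

Otherwise fix an outcome $Y$ and a union $X$ of its cells with deficiency at least $\kappa$. Lemma~\ref{lem:mat}(b) gives sets $J\subseteq X\setminus z'$ and $I\subseteq z'\setminus(X\cup Y)$ of size $\kappa$ such that $(z'\setminus I)\cup J$ is a tree of $G/\mathcal C$. Every cycle of $G/\mathcal C$ inside $z'\cup J$ therefore meets both $I$ and $J$. By Lemma~\ref{lem:classical}(a), there are $\lambda^{23}$ edge-disjoint such cycles. Choose one uniformly at random, and mark on it an edge $e\in I$ and an edge $f\in J$. These lie in different cells, so $a_f-a_e\notin\langle Q_j\rangle$ for some $j$. Append $a_f-a_e$ to that list, add the cycle to $\mathcal C$, and start the next round.

At most $N=2\lambda^{17}$ cycles are collected. So an edge belongs to $Z$ with probability at most $N\lambda^{-23}+\lambda^{-5}/2\le\lambda^{-5}$. From now on $\D,z',Y$ and the cells refer to the last round.

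\emph{The coordinates.} Let the columns of $B$ be a maximal dissociated list in $\D$. Every element of $\D$ is a combination of them with coefficients in $\{0,\pm1\}$. Two labels in one cell differ by a sum of at most $\lambda^7$ elements of $\D$, which gives the vectors $\xi_e$. Make each edge of $Z$ a cell of its own, with $\xi_e=0$.

\emph{The reserve.} A \emph{setting} is obtained from $\mathcal C$ by omitting one of the two marked edges of each collected cycle. Each cycle was found after contracting the earlier ones, so any setting together with any tree of $G/\mathcal C$ is a tree of $G$. For a column $b$ of $B$ and any $j$ we have $b\in\langle Q_j\rangle$. Hence the cycles belonging to $Q_j$ can be set in two ways whose label sums differ by exactly $b$. Assign $2\lambda^{11}$ lists to each column, and set half of them in each way. Set all other cycles arbitrarily. The resulting setting $A$ has the property that $a(A)+Bu$ is the label sum of a setting whenever $u\in\Z^s$ and $\|u\|_\infty\le\lambda^{11}$.

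\emph{The face.} Put $U=A\cup(z'\cap Y)$. The trees $T$ of $G$ with $T\cap Z=U$ are the unions of $U$ with trees of $G_Y$. Give the cells outside $Z$ distinct $\lambda$-bit names, and let $X_i$ be the union of those whose $i$-th bit is $1$. Let $\F$ be the face formed by the trees with $T\cap Z=U$ that lexicographically maximize $(|T\cap X_1|,\dots,|T\cap X_\lambda|)$. Any two of these trees are connected by single exchanges within $\F$. Such an exchange preserves every $|T\cap X_i|$, so it stays in one cell. This proves (i), and (iii) follows by changing the setting.

For (ii), note that $|\mathcal C\setminus z|\le N\kappa$. This also bounds the number of edges of $z\setminus\mathcal C$ that are missing from $z'$. Thus $U$ and $z\cap Z$ differ in at most $3N\kappa$ edges. By Lemma~\ref{lem:mat}(c), a tree that agrees with $z$ on $Z$ is within distance $3N\kappa$ of a tree $T$ with $T\cap Z=U$. Among such trees, $|T\cap X_i|$ varies by less than $2\kappa$, by the goodness of $Y$ applied to $X_i$ and to its complement. Apply Lemma~\ref{lem:mat}(b) to $X_1,\dots,X_\lambda$ in turn, each time within the face of maximizers so far. We reach $\F$ at total distance at most $3N\kappa+2\kappa\lambda\le\lambda^{64}$.
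\end{proof}

\paragraph{Finding the obstacle.}
A \emph{blocked instance} consists of a graph with an admissible labelling $a$, real costs $\hat c_e$ that differ pairwise by at most $\mu$, a tree $z$ minimizing $\hat c$, and a point $v\in\Lambda$ with $\|v-a(z)\|\le\lambda\mu$, such that
\begin{equation}\label{eq:blocked}
\text{no tree $T$ has $a(T)=v$ and $\hat c(T)<\hat c(z)+1$.}
\end{equation}
For $Z\subseteq E$, let $\delta^Z$ and $\Psi^Z$ be defined like $\delta_z$ and $\Psi_z$, with the maximum restricted to trees that agree with $z$ on $Z$. They are the deficiency and gap in a minor, so Lemma~\ref{lem:mat}(a) applies to them. They can only decrease when $Z$ grows. We write $\pi\cdot a$ for the function $e\mapsto\pi\cdot a_e$.

\begin{lemma}\label{lem:local}
In a blocked instance, for every outcome $Z$ of Lemma~\ref{lem:reserve} there are $\theta,\pi\in\R^d$ and $\phi:E\to\R$ such that $|\theta|\ge1/2$, $\|\pi\|\le\lambda^{10}$, $|\phi_e|\le2\lambda^{17}$, $\phi_e\equiv\theta\cdot a_e\pmod1$, and, for both signs,
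\[
\Psi^Z(\pi\cdot a-2\lambda^{10}\hat c\pm\phi)\le\lambda^{82}.
\]
\end{lemma}
\begin{proof}
Take a tree $T_0$ of $\F$ within distance $\lambda^{64}$ of $z$, and define
\[
K=\{\xi(y)-\xi(T_0):y\in\F,\ \hat c(y)\le\hat c(T_0)+\tfrac12\}+[-1,1]^s.
\]
We claim that
\begin{equation}\label{eq:free}
\text{no integer vector $u\in K+[-1,1]^s$ has $Bu=v-a(T_0)$.}
\end{equation}
Suppose $u$ is such a vector, arising from $y\in\F$. Lemma~\ref{lem:mat}(d), applied to $(\xi,\hat c)$, gives a tree $T$ of $\F$ with $\|\xi(T)-\xi(y)\|_\infty\le2(s+1)\lambda^7$ and $\hat c(T)\le\hat c(y)+(s+1)\mu$. By Lemma~\ref{lem:reserve}(i), $a(T)-a(T_0)=B(\xi(T)-\xi(T_0))$. Applying Lemma~\ref{lem:reserve}(iii) to $u-\xi(T)+\xi(T_0)$ gives a tree with label sum $v$ and cost at most $\hat c(z)+\frac12+(2\lambda^{64}+s+1)\mu$. This contradicts~\eqref{eq:blocked}.

Let $\sigma(\psi)=\max_{x\in K}\psi\cdot x$, and note that $\sigma(\psi)\ge\|\psi\|_1$. We next find $\theta,\pi\in\R^d$ and $k\in\Z^s$ with
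\begin{equation}\label{eq:dual}
|\theta|\ge\tfrac12,\qquad\|\pi\|\le\lambda^{10},\qquad
\sigma\bigl(B^\top\pi\pm(B^\top\theta+k)\bigr)\le\lambda^{10}.
\end{equation}

\emph{Case 1: $BK$ does not contain the unit ball of the span of $\Lambda$.} Then some unit vector $\alpha$ in this span has $\sigma(B^\top\alpha)\le1$. Take $\theta=\pi=\alpha/2$ and $k=0$, and use Lemma~\ref{lem:lattice}(b).

\emph{Case 2: $BK$ contains this ball.} Apply Lemma~\ref{lem:classical}(c) to $K_0=\{x\in K:\|Bx\|\le1\}$, obtaining $p$ and $\mathcal E$. Choose $q\in K_0$ with $Bq=-Bp$, and put $p'=(p+q)/2$. Then $Bp'=0$ and $p'+\frac12\mathcal E\subseteq K_0$. Round $p'$ to $u_1\in\Z^s$, and let $x=v-a(T_0)-Bu_1\in\Lambda$. We have
\[
\|x\|\le(\lambda+\lambda^{64}+\ell^2)\mu\le2\lambda^{-16}.
\]
By~\eqref{eq:free}, no integer $u\in\frac12\mathcal E$ has $Bu=x$. Lemma~\ref{lem:transfer} gives $\theta_0$ and $k$ with $1/4\le\tn{\theta_0\cdot x}\le|\theta_0|\,\|x\|$, so $|\theta_0|\ge\lambda^{16}/8$. Since $0\in K_0$, we have $K_0\subseteq2s\mathcal E$. Hence the functional $\psi_0=B^\top\theta_0+k$ has absolute value at most $28s^3\le\lambda^{10}$ on $K_0$. As $0$ is an interior point of $K_0$, convex duality gives
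\[
\max_{y\in K_0}\pm\psi_0\cdot y=\min_{\pi}\bigl(\sigma(B^\top\pi\pm\psi_0)+\|\pi\|\bigr).
\]
Let $\pi_\pm$ attain these two minima. Then $\|\pi_\pm\|\le\lambda^{10}$, and~\eqref{eq:dual} holds for $\pi=(\pi_++\pi_-)/2$ and $\theta=\theta_0+(\pi_+-\pi_-)/2$.

In either case, put $\psi=B^\top\theta+k$ and $\psi_\pm=B^\top\pi\pm\psi$. By~\eqref{eq:dual}, $\|\psi\|_1\le\lambda^{10}$. Let $\phi_e$ be $\psi\cdot\xi_e$ plus the fractional part of $\theta\cdot(a_e-B\xi_e)$. It satisfies the stated congruence and bound. Let $h_\pm=\pi\cdot a-2\lambda^{10}\hat c\pm\phi$. The function $\pi\cdot a\pm\phi$ differs from $\psi_\pm\cdot\xi$ by a constant on each cell. So for a tree $T$ of $\F$, with $\zeta=\hat c(T)-\hat c(T_0)$,
\[
h_\pm(T)-h_\pm(T_0)=\psi_\pm\cdot(\xi(T)-\xi(T_0))-2\lambda^{10}\zeta
\le\lambda^{10}\max\{1,2\zeta\}-2\lambda^{10}\zeta\le2\lambda^{10}.
\]
The first inequality holds because $(\xi(T)-\xi(T_0))/\max\{1,2\zeta\}\in K$. The second holds because $\zeta\ge\hat c(z)-\hat c(T_0)\ge-1/2$. Any two values of $h_\pm$ differ by at most $5\lambda^{17}$, so Lemma~\ref{lem:reserve}(ii) gives $\Psi^Z(h_\pm)\le2\lambda^{10}+10\lambda^{81}\le\lambda^{82}$.
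\end{proof}

\begin{lemma}\label{lem:global}
In a blocked instance there are $\theta\in2^{-2\lambda}\Z^d$ with $|\theta|\ge1/4$, a vector $\pi$ with $\|\pi\|\le\lambda^{14}$, and $\tau\in[0,\lambda^{14}]$ such that, for $j=0,1$ and both signs,
\[
\Psi_z(\pi\cdot a-\tau\hat c\pm f_j)\le\lambda^{108}.
\]
\end{lemma}
\begin{proof}
We remove the dependence on $Z$ from $\theta$, then from $\phi$, and then from $\pi$.

\emph{Fixing $\theta$.} Draw $2\ell$ independent outcomes $(Z_i,\theta_i,\pi_i,\phi_i)$ of Lemmas~\ref{lem:reserve} and~\ref{lem:local}. Call $i$ \emph{old} if $|\theta_i-\sum_{m<i}s_m\theta_m|\le2^{-\lambda}$ for some $s_m\in\{0,\pm1\}$, and \emph{new} otherwise. The subset sums of the $\theta_i$ with new indices are pairwise more than $2^{-\lambda}$ apart in $|\cdot|$. By Lemma~\ref{lem:lattice}(c), at most $\ell$ indices are new. So some index $i$ is old with probability at least $1/2$, and we can fix a value of $\theta_i$ for which this remains true. Round that value to $\theta\in2^{-2\lambda}\Z^d$. Then $|\theta|\ge1/4$.

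Condition the first $i-1$ outcomes on $i$ being old, and put $Z=\bigcup_{m<i}Z_m$. Each edge lies in $Z$ with probability at most $4\ell\lambda^{-5}=4\lambda^{-2}$. In every outcome, $\theta\in\sum s_m\theta_m+\alpha+\Lambda^*$ for some $\alpha$ with $\|\alpha\|\le2^{1-\lambda}$. Put
\[
\phi=\sum s_m\phi_m+\alpha\cdot a,\qquad\pi=\sum|s_m|\pi_m,\qquad\tau=4\lambda^{13},\qquad g_\pi=\pi\cdot a-\tau\hat c.
\]
Then $\phi_e\equiv\theta\cdot a_e\pmod1$, $|\phi_e|\le\lambda^{21}$ and $\|\pi\|\le\lambda^{14}$. Using subadditivity, $\Psi^Z(-\hat c)=0$ and $\Psi^Z(\pm\alpha\cdot a)\le1$, we get $\Psi^Z(g_\pi\pm\phi)\le\lambda^{86}$.

\emph{Reducing $\phi$ modulo $1$.} We have $f_j=\min_k|\phi-j/4-k|$, where $k$ ranges over at most $3\lambda^{21}$ integers. So $g_\pi+f_j$ is a minimum of maxima, and $g_\pi-f_j$ a maximum of minima, of at most $6\lambda^{21}$ functions of the form $g_\pi\pm\phi+\text{constant}$. Lemma~\ref{lem:mat}(a) gives
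\begin{equation}\label{eq:fold}
\Psi^Z(g_\pi\pm f_j)\le6\lambda^{107}.
\end{equation}
Here only $Z$ and $\pi$ are still random.

\emph{Fixing $\pi$.} Let $r=8\lambda$, and draw $2\lambda r$ independent copies of $(Z,\pi)$. A given edge lies in $2\lambda$ or more of the sets with probability at most $\binom{2\lambda r}{2\lambda}(4\lambda^{-2})^{2\lambda}\le(100/\lambda)^{2\lambda}<1/n$. Fix an outcome in which no edge does. By Lemma~\ref{lem:classical}(d), the copies split into $r$ groups whose vectors have a common point $\pi$ in their convex hulls. Let $Z^1,\dots,Z^r$ be the unions of the sets in each group. By monotonicity and convexity, \eqref{eq:fold} holds for this one $\pi$ and for each $Z^m$. Every edge lies in at most $r/4$ of the sets $Z^m$.

Now fix $X\subseteq E$. By Lemma~\ref{lem:mat}(b), some tree $T$ maximizing $|T\cap X|$ has $|T\triangle z|=2\delta_z(X)$. By Lemma~\ref{lem:mat}(c),
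\[
\delta^{Z^m}(X)\ge\delta_z(X)-|(T\triangle z)\cap Z^m|.
\]
Averaging over $m$ gives $\frac1r\sum_m\delta^{Z^m}(X)\ge\frac12\delta_z(X)$. Integrating over level sets, we conclude that $\Psi_z(g_\pi\pm f_j)\le12\lambda^{107}\le\lambda^{108}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Minimize $c(y)$ over the convex hull of the trees, subject to $a(y)=a(T^*)$. By linear programming duality, there is a vector $\pi_0$ such that the optimum lies in the face on which $\bar c=c-\pi_0\cdot a$ is minimal. By Lemma~\ref{lem:mat}(d), this face contains a tree $z$ with $\|a(z)-a(T^*)\|\le\lambda\mu$. Let $\gamma=\bar c(T^*)-\bar c(z)\ge0$.

We group the edges into integer \emph{levels} $\nu_e$, nondecreasing in $\bar c_e$, so that $z$ also minimizes $\nu$. If $\gamma>0$, put
\[
\nu_e=\lfloor\bar c_e/(\gamma\mu)+u\rfloor,\qquad\hat c=\bar c/\gamma-\mu\nu.
\]
For uniform $u\in[0,1)$ the expectation of $\nu(T^*)-\nu(z)$ is $1/\mu$, and we fix $u$ with $\nu(T^*)-\nu(z)\le1/\mu$. If $\gamma=0$, let $\nu$ number the distinct values of $\bar c$ in increasing order, and put $\hat c=0$; then $\nu(T^*)=\nu(z)$.

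For each level, contract the lower levels and delete the higher ones. Let $\hat G$ be the disjoint union of these minors. It has edge set $E$, and its trees are exactly the trees of $G$ that minimize $\nu$. An exchange that decreases $\nu$ also decreases $\bar c$. At most $1/\mu$ such exchanges lead from $T^*$ to a tree $\hat T$ of $\hat G$, which satisfies
\[
\hat c(\hat T)\le\hat c(z)+1,\qquad\|a(\hat T)-a(z)\|\le2.
\]

We claim that the conclusion of Lemma~\ref{lem:global} holds in $\hat G$. If $\gamma>0$, then $(\hat G,a,\hat c,z,a(T^*))$ is a blocked instance, because a tree violating~\eqref{eq:blocked} would be cheaper than $T^*$. Suppose $\gamma=0$. The trees of $\hat G$ have the same $\bar c$ and distinct costs, hence distinct label sums. By Lemma~\ref{lem:lattice}(c) there are at most $2^\ell$ of them. A set of deficiency $k$ yields $2^k$ trees, since each subset of the set $J$ in Lemma~\ref{lem:mat}(b) extends to a tree by edges of $z$. So all deficiencies in $\hat G$ are at most $\ell$. We may take $\pi=0$, $\tau=0$, and any $\theta\in2^{-2\lambda}\Z^d$ with $|\theta|\ge1/4$, which exists by Lemma~\ref{lem:lattice}(b).

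Put $g_0=\pi\cdot a-\tau\hat c$. Then $g_0(z)-g_0(\hat T)\le3\lambda^{14}$, so in $\hat G$
\[
\Psi_{\hat T}(g_0+f_j)+\Psi_{\hat T}(g_0-f_j)
=\Psi_z(g_0+f_j)+\Psi_z(g_0-f_j)+2\bigl(g_0(z)-g_0(\hat T)\bigr)\le3\lambda^{108}.
\]
Both terms on the left are nonnegative, so each is at most $3\lambda^{108}$.

Finally let $g=g_0-\nu$ and $h=g\pm f_j$. Any two values of $g_0\pm f_j$ differ by less than $1$. So $h$ is larger on lower levels, and a tree of $G$ maximizing $h$ is a tree of $\hat G$. Since $|\hat T\setminus T^*|$ and $\nu(T^*)-\nu(\hat T)$ are at most $1/\mu$, in $G$ we get $\Psi_{T^*}(h)\le3\lambda^{108}+2/\mu\le\lambda^{109}$. This is (i). A set $\{e:h_e>u\}$ consists of all levels below some level, together with part of that level. The levels are cut out by thresholds on $\bar c$, and on one level $h$ is affine in $(c_e,a_e,f_j(e))$. This is (ii).
\end{proof}

\paragraph{Main algorithm.}
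We first show how a set of small deficiency splits the problem.

\begin{lemma}\label{lem:split}
Let $T^*$ be a tree with $\delta_{T^*}(X)\le k$. There is a graph $G_1$, obtained from $(V,X)$ by identifying at most $2k$ pairs of vertices, such that $T^*\cap X$ is a tree of $G_1$, and $F\cup(T^*\setminus X)$ is a tree of $G$ for every tree $F$ of $G_1$.
\end{lemma}
\begin{proof}
Let $(V_1,X_1)$ be the union of the components of $(V,X)$ that $T^*\cap X$ does not connect. There are at most $k$ of them, so the forest $(V_1,T^*\cap X_1)$ has at most $2k$ components. Identify those vertices of $V_1$ that are connected in $T^*\setminus X_1$. The forest stays acyclic, so each identification merges two of its components, and at most $2k$ are needed. On $X_1$ we have obtained the graph $G/(T^*\setminus X_1)$ restricted to $X_1$. Thus $T^*\cap X_1$ is a tree of it, and replacing it by any other gives a tree of $G$. In each remaining component of $(V,X)$, we may then replace one spanning tree by another.
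\end{proof}

Call $X\subseteq E$ \emph{simple} if there is a Boolean circuit of size at most $\lambda^7$, mapping each weight $w$ to a vector $\chi(w)$ of at most $\lambda+2$ integers, such that $X=H_1\cup(H_2\cap H_3)$, where each $H_i$ consists of the edges on which some affine function of $(c_e,\chi(w_e))$ is positive. For one circuit there are $(2n)^{O(\lambda)}$ possible sets $H_i$. They can be listed by inserting the edges one at a time and testing each extension by linear programming. So all simple sets can be listed in time $2^{\lambda^{O(1)}}$. We run Algorithm~\ref{alg} with depth $D=16\lambda$. It never computes the labels, which appear only in the analysis.

\begin{algorithm}[!htbp]
\caption{\textsc{Solve}$(G,t,D)$}\label{alg}
\begin{algorithmic}[1]
\State Let a minimum-cost tree of $G$ be the first candidate.
\If{$D>0$}
\For{each simple $X$, each $t_1\in\{0,\dots,t\}$, and each $G_1$ obtained from $(V,X)$ by identifying at most $2\lambda^{200}$ pairs of vertices}
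\State $F_1\gets\textsc{Solve}(G_1,t_1,D-1)$.
\State Obtain $G_2$ from $G$ by contracting $F_1$ and deleting $X\setminus F_1$.
\State $F_2\gets\textsc{Solve}(G_2,t-t_1,D-1)$.
\State Add $F_1\cup F_2$ as a candidate. (Skip this iteration if either call fails.)
\EndFor
\EndIf
\State Return the cheapest candidate that is a tree of $G$ of weight $t$; fail if there is none.
\end{algorithmic}
\end{algorithm}

The last lemma shows that we make progress on a set of edges by recording their phases as a new coordinate.

\begin{lemma}\label{lem:lift}
Let $a$ be admissible, $|\theta|\ge1/4$, and $e_0\in E'\subseteq E$. Let $\phi_e\equiv\theta\cdot(a_e-a_{e_0})\pmod1$ be rational numbers with $\phi_{e_0}=0$. Then the lattice $\Lambda^+$ of the labels $(a_e-a_{e_0},8\phi_e)$, $e\in E'$, has $\det\Lambda^+\ge2\det\Lambda$.
\end{lemma}
\begin{proof}
Dropping the last coordinate maps $\Lambda^+$ onto a sublattice $\Lambda'$ of $\Lambda$, and $\det\Lambda'\ge\det\Lambda$ by Lemma~\ref{lem:lattice}(a). Every $(x,y)\in\Lambda^+$ has $y/8\equiv\theta\cdot x\pmod1$. So if the map has a nonzero kernel, that kernel lies in $\{0\}\times8\Z$, and $\det\Lambda^+\ge8\det\Lambda'$. Otherwise $\Lambda^+=\{(x,8\alpha\cdot x):x\in\Lambda'\}$ for some $\alpha$ in the span of $\Lambda'$, and
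\[
\det\Lambda^+=\sqrt{1+64\|\alpha\|^2}\,\det\Lambda'.
\]
If $\Lambda'\ne\Lambda$, we are done by Lemma~\ref{lem:lattice}(a). If $\Lambda'=\Lambda$, then $\theta-\alpha\in\Lambda^*$, so $\|\alpha\|\ge1/4$.
\end{proof}

\begin{theorem}\label{thm:exact}
\textsc{ExactTree} can be solved deterministically in time $2^{\polylog(n\wmax)}$, for costs of arbitrary size.
\end{theorem}
\begin{proof}
We discard isolated vertices, so every graph has at most $2n$ vertices. Each call then has $2^{\lambda^{O(1)}}$ iterations, and the depth is $16\lambda$. This gives the running time.

The algorithm only returns feasible trees, so it suffices to show that the optimum $T^*$ becomes a candidate. Suppose $X$ is simple and $\delta_{T^*}(X)\le\lambda^{200}$. Take $G_1$ from Lemma~\ref{lem:split} and $t_1=w(T^*\cap X)$, and form $G_2$ with $F_1=T^*\cap X$. For $i=1,2$, any tree of $G_i$ is completed to a tree of $G$ by the edges of $T^*$ outside $G_i$. This has two consequences. The part of $T^*$ in $G_i$ is the unique optimum for its weight, so $T^*$ is found if both calls are correct. Also, restricting any edge set to $G_i$ does not increase its deficiency, and simple sets stay simple.

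It remains to choose the sets $X$ so that, within depth $16\lambda$, every subproblem has edges of only one weight (or no edges). Line~1 solves such subproblems. We proceed in \emph{stages} of eight splits. We start with the labels $a_e=\mu w_e/(2\wmax)$, and before each stage we translate the labels so that one of them is $0$. The first coordinate always determines the weight. So $T^*$ is cheapest for its label sum, and $\Lambda\neq\{0\}$ unless all weights are equal. We check the remaining conditions for admissibility, and the simplicity of our sets, below.

\emph{One stage.} Put $\beta=\lambda^{-82}$ and apply Theorem~\ref{thm:structure}. For each of its four functions $h$, take a median of the values $h_e$. By Lemma~\ref{lem:mat}(a), each of the two open intervals of length $\beta/4$ adjacent to the median contains a threshold $u$ with
\[
\delta_{T^*}(\{e:h_e>u\})\le4\lambda^{109}/\beta\le\lambda^{200}.
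\]
Split successively along these eight sets. Consider a resulting subproblem, with edge set $E'$. If $|E'|\le|E|/2$, we keep its labels, and $\det\Lambda$ does not decrease.

Otherwise $E'$ lies between the two thresholds of each of the four functions. Then $f_0$ and $f_1$ each vary by at most $\beta/2$ on $E'$. For all reals $x,y$,
\[
\tn{x-y}\le\bigl|\tn{x}-\tn{y}\bigr|+\bigl|\tn{x-\tfrac14}-\tn{y-\tfrac14}\bigr|.
\]
Indeed, if $x,y$ lie in equal or adjacent quarters of the circle, one of the two terms on the right equals the left side. If they lie in opposite quarters, the right side is at least $1/2$. So the phases on $E'$ are pairwise within $\beta$. We \emph{lift} the labels by Lemma~\ref{lem:lift}, choosing $|\phi_e|\le\beta$.

\emph{The number of stages.} After $i\le\lambda$ lifts, the labels have dimension $i+1$ and diameter at most $\mu/2+16i\beta\le\mu$. Moreover,
\[
2^i\mu/(2\wmax)\le\det\Lambda\le1.
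\]
By the choice of $\lambda$, this forces $i\le\lambda-2$, and the labels remain admissible. The number of edges can be halved at most $\lambda$ times. So every branch ends within $2\lambda$ stages.

\emph{Simplicity.} Initially the labels have a common denominator $q\le2^\lambda$. We may reduce $\theta$ modulo $q\Z^d\subseteq\Lambda^*$, and a lift multiplies the common denominator by at most $2^{2\lambda}$. So all numbers have $O(\lambda^2)$ bits. After clearing denominators, $(a_e,f_0(e),f_1(e))$ is computed from $w_e$ by $O(\lambda^2)$ additions, multiplications, comparisons and remainders on such numbers. This is a circuit of size $O(\lambda^6)$. By Theorem~\ref{thm:structure}(ii), all sets that we used are simple.
\end{proof}

For spanning tree knapsack, we apply Theorem~\ref{thm:exact} with costs $-p_e$ to every target $t\le\min\{W,n\wmax\}$. Alternatively, we exchange the roles of the two sets of numbers: for every total profit up to $n\pmax$, we find the lightest tree with exactly that profit. Both approaches also work for minimization.

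\begin{theorem}\label{thm:knapsack}
Spanning tree knapsack and the constrained minimum spanning tree problem can be solved deterministically in time $2^{\polylog(n\cdot\min\{\wmax,\pmax\})}$.
\end{theorem}

With $m$ budgets, write the $m$ weights of an edge as the digits of one number in base $n\wmax+1$, and try all vectors of totals. This gives time $2^{\poly(m\log(n\wmax))}$, still for arbitrary profits.

\section{Approximation in $2^{\polylog(n/\eps)}$ Time}

Since Theorem~\ref{thm:knapsack} allows arbitrary weights, the rounding used for ordinary knapsack~\cite{IK} now applies without touching the budget. Guess the largest profit $p^*$ of an edge in an optimal tree, and delete all edges of larger profit. If $p^*=0$, any remaining feasible tree is optimal. Otherwise replace $p_e$ by $\lfloor np_e/(\eps p^*)\rfloor\le n/\eps$, and solve the rounded instance exactly. After scaling back, rounding changes the value of any tree by at most $\eps p^*$, which is at most $\eps$ times the optimum. We return the best tree over all guesses. The same argument applies to minimization, and we obtain:

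\begin{theorem}\label{thm:approx}
For every $\eps\in(0,1)$, one can deterministically compute in time $2^{\polylog(n/\eps)}$ a $(1-\eps)$-approximation for spanning tree knapsack and a $(1+\eps)$-approximation for the constrained minimum spanning tree problem. In both cases the tree has weight at most $W$.
\end{theorem}

\begin{thebibliography}{99}\small
\bibitem{AAN} V.~Aggarwal, Y.~P. Aneja and K.~P.~K. Nair. Minimal spanning tree subject to a side constraint. \emph{Comput. Oper. Res.} 9, 1982.
\bibitem{BP} F.~Barahona and W.~R. Pulleyblank. Exact arborescences, matchings and cycles. \emph{Discrete Appl. Math.} 16, 1987.
\bibitem{Bri} K.~Bringmann. Knapsack with small items in near-quadratic time. \emph{STOC} 2024.
\bibitem{Chang} M.-C. Chang. A polynomial bound in Freiman's theorem. \emph{Duke Math. J.} 113, 2002.
\bibitem{CMZa} L.~Chen, Y.~Mao and G.~Zhang. Subset sum and integer programming feasibility test in near-optimal time. arXiv:2610.12953, 2026.
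\bibitem{CMZb} L.~Chen, Y.~Mao and G.~Zhang. Bounded integer programming in almost $N^{2d}$ time. arXiv:2610.25955, 2026.
\bibitem{DKS} I.~Doron-Arad, A.~Kulik and H.~Shachnai. Lower bounds for matroid optimization problems with a linear constraint. \emph{ICALP} 2024.
\bibitem{ERW} F.~Eisenbrand, L.~Rohwedder and K.~W\k{e}grzycki. Sensitivity, proximity and FPT algorithms for exact matroid problems. \emph{FOCS} 2024.
\bibitem{EP} P.~Erd\H{o}s and L.~P\'osa. On the maximal number of disjoint circuits of a graph. \emph{Publ. Math. Debrecen} 9, 1962.
\bibitem{GRSZ} F.~Grandoni, R.~Ravi, M.~Singh and R.~Zenklusen. New approaches to multi-objective optimization. \emph{Math. Program.} 146, 2014.
\bibitem{HL} R.~Hassin and A.~Levin. An efficient polynomial time approximation scheme for the constrained minimum spanning tree problem using matroid intersection. \emph{SIAM J. Comput.} 33, 2004.
\bibitem{Has} J.~H\aa stad. Dual vectors and lower bounds for the nearest lattice point problem. \emph{Combinatorica} 8, 1988.
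\bibitem{HX} Q.~He and Z.~Xu. Simple and faster algorithms for knapsack. arXiv:2308.11307, 2023.
\bibitem{HCP} S.-P. Hong, S.-J. Chung and B.~H. Park. A fully polynomial bicriteria approximation scheme for the constrained spanning tree problem. \emph{Oper. Res. Lett.} 32, 2004.
\bibitem{IK} O.~H. Ibarra and C.~E. Kim. Fast approximation algorithms for the knapsack and sum of subset problems. \emph{J. ACM} 22, 1975.
\bibitem{Jin} C.~Jin. 0-1 knapsack in nearly quadratic time. \emph{STOC} 2024.
\bibitem{JM} C.~Jin and X.~Mao. Subset sum in almost-linear time. arXiv:2610.20742, 2026.
\bibitem{John} F.~John. Extremum problems with inequalities as subsidiary conditions. In \emph{Studies and Essays Presented to R.~Courant}, 1948.
\bibitem{Len} H.~W. Lenstra, Jr. Integer programming with a fixed number of variables. \emph{Math. Oper. Res.} 8, 1983.
\bibitem{LS} N.~Linial and M.~Saks. Low diameter graph decompositions. \emph{Combinatorica} 13, 1993.
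\bibitem{PY} C.~H. Papadimitriou and M.~Yannakakis. On the approximability of trade-offs and optimal access of web sources. \emph{FOCS} 2000.
\bibitem{RG} R.~Ravi and M.~X. Goemans. The constrained minimum spanning tree problem. \emph{SWAT} 1996.
\bibitem{Sav} W.~J. Savitch. Relationships between nondeterministic and deterministic tape complexities. \emph{J. Comput. Syst. Sci.} 4, 1970.
\bibitem{Sch} A.~Schrijver. \emph{Combinatorial Optimization: Polyhedra and Efficiency}. Springer, 2003.
\bibitem{Tve} H.~Tverberg. A generalization of Radon's theorem. \emph{J. London Math. Soc.} 41, 1966.
\bibitem{Zhou} H.~Zhou. Bounded knapsack in truly subquadratic time. arXiv:2611.15792, 2026.
\end{thebibliography}
\end{document}
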